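\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Gm}{\mathbf{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\pD}{{}^{\mathrm{p}}\!D}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
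\newtheorem{rmk}[equation]{Remark}

\title[Artin--Grothendieck vanishing with compact supports]{Absolute Integral Closures and Artin--Grothendieck Vanishing with Compact Supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the absolute integral closure of an integral Tate algebra over an algebraically closed $p$-adic field is flat modulo $p$. We deduce the compactly supported form of Artin--Grothendieck vanishing for $\Fp$-sheaves on arbitrary affinoid and Stein spaces. We also deduce that the mod $p$ nearby cycles of every admissible formal scheme are perverse left $t$-exact, as expected by Gabber and Zavyalov. Using their partial algebraization theorem, we then prove that the first cohomology group outside the vanishing range is finite. For a smooth affinoid $X$ of pure dimension $d$, this says that $\rH^i_c(X,\Fp)$ is zero for $i<d$ and finite for $i=d$. It can be infinite for $i=d+1$.
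\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Absolute integral closures}

For a domain $R$, let $R^+$ be its integral closure in an algebraic closure of its fraction field. Hochster and Huneke \cite{HH} discovered that $R^+$ is Cohen--Macaulay when $R$ is an excellent local domain of characteristic $p$. Bhatt extended this to mixed characteristic. We need his theorem in the following form.

\begin{thm}[Bhatt; {\cite[Th.~1.1 and Th.~5.16]{Bhatt}}]\label{thm:bhatt}
Let $B$ be an excellent regular domain. Then $B^+/p$ is flat over $B/p$.
\end{thm}

From now on, $C$ is an algebraically closed non-archimedean field of mixed characteristic $(0,p)$. Formal models of affinoid spaces over $C$ are not noetherian, and the singular ones need not be algebraizable \cite[App.~B]{GZ}. However, Gabber and Zavyalov observe that $\O_C\langle x_1,\dots,x_d\rangle$ is a filtered colimit of smooth $\O_C$-algebras \cite[Rmk.~B.7]{GZ}. These algebras have unbounded dimension, so they give no direct upper bound on cohomological degrees. Flatness, on the other hand, survives in the limit.

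\begin{thm}[Flatness; Corollary~\ref{cor:flat}]\label{thm:intro-flat}
Let $R=\O_C\langle x_1,\dots,x_d\rangle$. Then $R^+/p$ is flat over $R/p$.
\end{thm}

This is the source of all the lower bounds on cohomological degrees in this paper.

\subsection{Artin--Grothendieck vanishing with compact supports}

On an affine variety, the Artin--Grothendieck theorem has two halves: a perverse sheaf has no cohomology in positive degrees, and no compactly supported cohomology in negative degrees \cite[\S 4.1]{BBD}. Verdier duality exchanges them. For affinoid spaces, the first half was proved with coefficients prime to $p$ by Hansen \cite{Hansen} and Bhatt--Mathew \cite{BM}, and with $p$-torsion coefficients by Gabber and Zavyalov.

\begin{thm}[Gabber--Zavyalov; {\cite[Th.~1.10]{GZ}}]\label{thm:GZ}
Let $X$ be an affinoid space over $C$, and let $\mathcal F$ be a Zariski-constructible sheaf of $\Fp$-modules on $X$. Then $\rH^i(X,\mathcal F)=0$ for $i>\dim X$.
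\end{thm}

With $\Fp$-coefficients, one cannot get the second half by taking dual vector spaces. For instance, the closed unit disc has $\rH^0=\Fp$, while its $\rH^2_c$ is infinite (Lemma~\ref{lemma:example}). Our main result is that the second half nevertheless holds, and that finiteness, which fails in general, holds in the boundary degree.

\begin{thm}[Vanishing and finiteness; Theorems~\ref{thm:vanishing} and~\ref{thm:finite}]\label{thm:intro-main}
Let $X$ be an affinoid space over $C$, and let $P\in \pD^{\geq 0}_{zc}(X,\Fp)$, for example a perverse Zariski-constructible sheaf. Then
\begin{enumerate}
\item $\rH^i_c(X,P)=0$ for $i<0$;
\item for every Weierstrass domain $X'\subset X$, the map $\rH^0_c(X',P)\to \rH^0_c(X,P)$ is injective;
\item the group $\rH^0_c(X,P)$ is finite.
\end{enumerate}
\end{thm}

We make no assumption on the singularities or the reduction of $X$. By the example of the disc, part (3) does not extend to $\rH^1_c(X,P)$.

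\begin{cor}[Stein spaces; Corollary~\ref{cor:stein}]\label{cor:intro-stein}
Let $X$ be a Stein space over $C$, and let $P\in \pD^{\geq 0}_{zc}(X,\Fp)$. Then $\rH^i_c(X,P)=0$ for $i<0$, and $\rH^0_c(X,P)$ is a countable increasing union of finite groups.
\end{cor}

The closest earlier results known to us are the following.
\begin{enumerate}
\item For coefficients prime to $p$, the analogues of parts (1) and (3) follow from the constructibility and $t$-exactness of nearby cycles; see \cite[\S 4]{BH}.
\item For smooth Stein spaces, compactly supported pro-\'etale cohomology with coefficients in $\mathbf Q_p$ is studied through $p$-adic Hodge theory in \cite{AGN}.
\item For perverse $\Fp$-sheaves on affine varieties of characteristic $p$, the analogue of part (1) is known; see \cite{BBLSZ}. We need it without constructibility and include a proof (Proposition~\ref{prop:char-p}).
\end{enumerate}

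\subsection{Nearby cycles}

Let $\X$ be an admissible formal $\O_C$-scheme, with generic fiber $\X_\eta$, special fiber $\X_s$, and nearby cycles functor $\rR\lambda_*$. It was claimed in \cite[Th.~4.2]{BH} that Theorem~\ref{thm:GZ} would make $\rR\lambda_*$ perverse $t$-exact with $\Fp$-coefficients. Gabber and Zavyalov show that right $t$-exactness fails for the affine line \cite[\S 4.3]{GZ}. They expect left $t$-exactness to hold, and report that a proof is forthcoming when $\X$ is algebraizable. We prove it for all $\X$, again together with finiteness in the boundary degree.

\begin{thm}[Left exactness of nearby cycles; Theorems~\ref{thm:nearby} and~\ref{thm:local-finite}]\label{thm:intro-nearby}
For every admissible formal $\O_C$-scheme $\X$, the functor
\[
\rR\lambda_*\colon D^b_{zc}(\X_\eta,\Fp)\to D^+(\X_s,\Fp)
\]
is perverse left $t$-exact. If $\X$ is quasi-compact, $Z\subset\X_s$ is closed of dimension at most $e$, and $P\in\pD^{\geq0}_{zc}(\X_\eta,\Fp)$, then $\rH^i_Z(\X_s,\rR\lambda_*P)$ is zero for $i<-e$ and finite for $i=-e$.
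\end{thm}

This extends Scholze's finiteness theorem for proper spaces to some of their open subspaces.

\begin{cor}[Corollary~\ref{cor:concave}]\label{cor:intro-concave}
Suppose that $\X_\eta$ is smooth and proper of pure dimension $d$. Let $\U\subset\X$ be an open subset whose complement has dimension at most $d-c$, and let $L$ be an $\Fp$-local system on $\X_\eta$. Then $\rH^i(\X_\eta,L)\to\rH^i(\U_\eta,L)$ is bijective for $i\leq c-2$, and $\rH^{c-1}(\U_\eta,L)$ is finite.
\end{cor}

We now describe the proofs. Bhatt proves Theorem~\ref{thm:bhatt} by viewing the constant sheaf on an absolute integral closure as an ind-perverse sheaf. We use his idea in the opposite direction: these sheaves suffice to test left $t$-exactness, and their nearby cycles are controlled by Theorem~\ref{thm:intro-flat}. The argument gives more than Theorem~\ref{thm:intro-nearby}. The nearby cycles remain in $\pD^{\geq0}$ after restriction to any Cartier divisor contained in the special fiber (Proposition~\ref{prop:divisor}). This yields Theorem~\ref{thm:intro-main}(2). To prove finiteness, we algebraize one coordinate as in \cite{GZ}, let its radius grow using part (2), and integrate along the resulting affine line. That lowers the dimension by one.

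\begin{rmk}
Our results complement Theorem~\ref{thm:GZ} and do not reprove it. They say nothing about non-algebraic Zariski-constructible sheaves over fields of characteristic $p$. We also do not prove that the zeroth perverse cohomology of $\rR\lambda_*P$ is constructible, although Theorem~\ref{thm:intro-nearby} suggests this.
\end{rmk}

\subsection{Conventions}\label{section:conventions}

We write $\m$ for the maximal ideal of $\O_C$ and $k$ for its residue field. We put $T_d=\O_C\langle x_1,\dots,x_d\rangle$ and denote the closed unit polydisc by $\D^d$. An $\O_C$-algebra is \emph{admissible} if it is flat and topologically of finite type. All sheaves are \'etale sheaves of $\Fp$-modules. Compactly supported cohomology of rigid spaces is that of \cite[Ch.~5]{Huber}. A \emph{Stein space} is a partially proper space that is the union of a sequence of affinoid opens, each a Weierstrass domain in the next.

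We use perversity conditions on two kinds of schemes $Y$, each with a dimension function $\delta$. If $Y$ is of finite type over $k$, then $\delta(y)=\dim\overline{\{y\}}$. If $Y$ is of finite type over a $C$-affinoid algebra $A$ and $y$ lies over $\mathfrak p$, then $\delta(y)=\dim A/\mathfrak p+\operatorname{trdeg}(k(y)/k(\mathfrak p))$; see \cite[App.~A]{GZ}. For $K\in D^+(Y)$, let $i_y^!K$ be the restriction to $y$ of $i^!K$, where $i$ is the inclusion of $\overline{\{y\}}$. Following \cite{Gabber}, we put
\[
\pD^{\geq0}(Y)=\big\{K\in D^+(Y) \mid i_y^!K\in D^{\geq-\delta(y)}\text{ for all }y\in Y\big\}.
\]
No constructibility is required here.

For $X=\Spa(A,A^\circ)$, analytification is an equivalence $D^b_c(\Spec A)\simeq D^b_{zc}(X)$ that identifies $D^b_c\cap\pD^{\geq0}$ with $\pD^{\geq0}_{zc}(X)$; see \cite[Th.~1.7]{Hansen} and \cite[\S\S 3--4]{BH}. We use the same letter for a complex and its analytification. The category $\pD^{\geq0}_{zc}$ is stable under restriction to open subspaces.

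\section{Absolute integral closures}

\subsection{Flatness}

In this subsection we prove Theorem~\ref{thm:intro-flat} by approximation.

\begin{defn}
A ring $R$ is \emph{ind-regular} if every homomorphism from a finite type $\Z$-algebra to $R$ factors through a regular finite type $\Z$-algebra.
\end{defn}

\begin{lemma}\label{lemma:ind-regular}
The ring $T_d$ is ind-regular.
\end{lemma}

\begin{proof}
The case $d=0$ is well known; see \cite{AD}. Namely, let $B\subset\O_C$ be a finitely generated subring, and let $Y\to\Spec B$ be a regular alteration \cite[Th.~8.2]{deJong}. The map $\Spec C\to\Spec B$ lifts to $Y$ because $C$ is algebraically closed. By properness, the lift extends to $\Spec\O_C$, and the extension factors through an affine open of $Y$.

In general, $T_d$ is a filtered colimit of smooth $\O_C[x_1,\dots,x_d]$-algebras. This is \cite[Rmk.~B.7]{GZ}, which rests on theorems of Popescu and Tang. So a map from a finite type $\Z$-algebra $B$ to $T_d$ factors through a smooth $\O_C$-algebra. This algebra and the map from $B$ descend to a smooth algebra $E$ over a finitely generated subring $B_1\subset\O_C$. If $B_1\to B_2\to\O_C$ is a factorization with $B_2$ regular of finite type, then $B\to T_d$ factors through the regular ring $E\otimes_{B_1}B_2$.
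\end{proof}

\begin{proposition}\label{prop:flat}
Let $R$ be an ind-regular domain of characteristic $0$. Then $R^+/p$ is flat over $R/p$.
\end{proposition}

\begin{proof}
We check the equational criterion for flatness. Consider a relation
\[
a_1s_1+\dots+a_ns_n=ps_0,\qquad a_i\in R,\quad s_i\in R^+.
\]
Choose monic polynomials $F_i\in R[X]$ with $F_i(s_i)=0$, and put
\[
S=R[X_0,\dots,X_n]/(F_0(X_0),\dots,F_n(X_n)),\qquad r=a_1X_1+\dots+a_nX_n-pX_0\in S.
\]
The ring $S$ is finite free over $R$. The kernel $\q$ of the map $S\to R^+$ given by $X_i\mapsto s_i$ lies over $(0)$, so it is a minimal prime. Since $r\in\q$, there are $t\in S\smallsetminus\q$ and $N\geq1$ with $tr^N=0$.

The elements $a_i$, $F_i$, $t$ and the identity $tr^N=0$ are defined over a finitely generated subring of $R$. Hence they are defined over a regular finite type $\Z$-algebra $B$ mapping to $R$. Passing to a connected component, we may assume that $B$ is a domain. Let $S_B$ be the corresponding finite free $B$-algebra, and choose a minimal prime $\q_0$ of $S_B$ inside the kernel of $S_B\to R^+$. Then $t\notin\q_0$, so $r\in\q_0$. By flatness, $\q_0\cap B=0$. Thus $S_B/\q_0$ is a finite extension domain of $B$, and we embed it in $B^+$.

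The map $S_B/\q_0\to R^+$ extends to $B^+$. Indeed, choose a prime of $B^+$ over its kernel. The quotient by this prime is a domain integral over a subring of $R^+$, so it embeds in $R^+$ over that subring.

Our relation is now the image of a relation in $B^+/p$ with coefficients in $B/p$. That relation is trivial by Theorem~\ref{thm:bhatt}, so ours is trivial as well.
\end{proof}

\begin{cor}\label{cor:flat}
The ring $T_d^+/p$ is flat over $T_d/p$.
\end{cor}

\begin{proof}
Combine Lemma~\ref{lemma:ind-regular} and Proposition~\ref{prop:flat}.
\end{proof}

\subsection{Depth}

We next turn flatness into a bound on \'etale local cohomology.

\begin{lemma}\label{lemma:noether}
Let $R$ be a non-zero admissible $\O_C$-algebra with $\dim R[1/p]=d$, let $0\leq e\leq d$, and let $Z\subset\Spec R/\m R$ be closed of dimension at most $e$. Then there is a finite injective map $T_d\to R$ such that $x_{e+1},\dots,x_d$ vanish on $Z$.
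\end{lemma}

\begin{proof}
The $k$-algebra $R/\m R$ has dimension $d$ by \cite[Th.~0.9.2.10]{FK}. By \cite[Th.~13.3]{Eisenbud}, there is a finite map $k[x_1,\dots,x_d]\to R/\m R$ such that $x_{e+1},\dots,x_d$ vanish on $Z$. Lift it to a map $T_d\to R$. The lift is finite modulo $p$, since every element of $\m/p\O_C$ is nilpotent. So it is finite by completeness. It is injective because $T_d[1/p]$ is a domain of dimension $d$.
\end{proof}

\begin{proposition}\label{prop:depth}
Let $S$ be an admissible $\O_C$-domain with $\dim S[1/p]=d$, let $u\in S$ divide a power of $p$, and let $Z\subset\Spec S/\m S$ be closed of dimension at most $e$. Let $i$ be the inclusion of the preimage of $Z$ in $\Spec S^+/u$. Then $i^!\Fp\in D^{\geq d-e}$.
\end{proposition}

\begin{proof}
We may assume that $e\leq d$. Replacing $u$ by a root in $S^+$ does not change the \'etale site of $\Spec S^+/u$. Since $S^+$ is normal, we may therefore assume that $u$ is an element of $S^+$ dividing $p$.

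Choose $T_d\to S$ as in Lemma~\ref{lemma:noether}, so that $S^+=T_d^+$. Put $J=(p,x_{e+1},\dots,x_d)$. By Corollary~\ref{cor:flat}, these $d-e+1$ elements form a regular sequence in $S^+$. Hence $\rH^n_J(S^+)=0$ for $n\leq d-e$. As $u$ is a non-zero element of a domain, we get
\[
\rH^n_J(S^+/u)=0\qquad\text{for }n<d-e.
\]
By flat base change, the same holds for every \'etale $S^+/u$-algebra. The Artin--Schreier sequence now shows that the local cohomology sheaves of $\Fp$ along $\mathrm V(J)$ vanish in degrees less than $d-e$. The preimage of $Z$ is a closed subset of $\mathrm V(J)$, and taking sections with supports is left exact. This gives the claim.
\end{proof}

\section{Perverse left exactness of nearby cycles}

The aim of this section is the vanishing part of Theorem~\ref{thm:intro-nearby}.

\subsection{Preliminary reductions}

All schemes in this subsection are as in \S\ref{section:conventions}.

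\begin{lemma}\label{lemma:basic}
\begin{enumerate}
\item If $h$ is quasi-finite and $i$ is a closed immersion, then $\rR h_*$ and $i^!$ preserve $\pD^{\geq0}$.
\item Let $Y$ be regular of characteristic $0$, with $\delta=d$ at its generic points. Then $L[d]\in\pD^{\geq0}(Y)$ for every local system $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because sections with supports commute with direct images and $\delta(h(y))=\delta(y)$. For part (2), let $y$ have codimension $c=d-\delta(y)$. By purity \cite[Exp.~XVI]{ILO}, the complex $i_y^!L[d]$ sits in degree $2c-d\geq-\delta(y)$.
\end{proof}

For $y\in Y$, let $\overline y$ be the spectrum of an algebraic closure of $k(y)$. We write $\iota_y\colon y\to Y$ and $\iota_{\overline y}\colon\overline y\to Y$ for the natural maps, and put
\[
I_y=\iota_{\overline y,*}\Fp=\rR\iota_{\overline y,*}\Fp.
\]

\begin{rmk}\label{rmk:aic}
Let $V^+$ be the normalization of an integral scheme $V$ in an algebraic closure of its function field. The local rings of $V^+$ are strictly henselian domains with algebraically closed fraction field. So the derived direct image of $\Fp$ from the generic point of $V^+$ is $\Fp$. In particular, $I_y$ is the direct image of $\Fp$ along the integral map $\overline{\{y\}}{}^+\to Y$.
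\end{rmk}

\begin{lemma}\label{lemma:devissage}
Let $\Phi$ be a triangulated functor from $D^+(Y)$ to the derived category of sheaves on a site. Suppose that $\Phi$ preserves $D^{\geq0}$ and commutes with direct sums in $D^{\geq0}$. Let $m$ be an integer such that $\Phi(I_y)\in D^{\geq\delta(y)+m}$ for all $y\in Y$. Then $\Phi$ sends $\pD^{\geq0}(Y)$ into $D^{\geq m}$.
\end{lemma}

\begin{proof}
Let $K\in\pD^{\geq0}(Y)$, and let $K_v$ be its complex of derived sections with supports in the family of closed subsets on which $\delta\leq v$. This is the coniveau filtration. It is finite, and
\[
\operatorname{cone}(K_{v-1}\to K_v)\simeq\bigoplus_{\delta(y)=v}\rR\iota_{y,*}\,i_y^!K.
\]
The formula comes from the localization triangles, by passing to the colimit over the closed subsets. So it is enough to treat $K=\rR\iota_{y,*}M$ with $M\in D^{\geq-\delta(y)}(y)$.

Let $\epsilon\colon\overline y\to y$ be the projection. Every sheaf $N$ on $y$ embeds in $\epsilon_*\epsilon^*N$, which is a direct sum of copies of $\epsilon_*\Fp$ and is acyclic for $\iota_{y,*}$. Hence $K$ is represented by a complex in degrees $\geq-\delta(y)$ whose terms are direct sums of copies of $I_y$. By hypothesis, $\Phi$ sends each bounded stupid truncation of this complex into $D^{\geq m}$. It also sends the part in degrees $\geq m$ into $D^{\geq m}$. The lemma follows.
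\end{proof}

\subsection{Restriction to vertical divisors}

The next proposition with $u=p$ is left $t$-exactness. Other choices of $u$ will be needed for Weierstrass domains.

\begin{proposition}\label{prop:divisor}
Let $R$ be an admissible $\O_C$-algebra, and let $j\colon\Spec R[1/p]\to\Spec R$ be the inclusion. Let $u\in R$ divide a power of $p$, and put $E=\Spec R/(u,\m)$. For $K\in\pD^{\geq0}(\Spec R[1/p])$ and any closed immersion $i\colon Z\to E$ with $\dim Z\leq e$, we have
\[
i^!\big((\rR j_*K)|_E\big)\in D^{\geq-e}(Z).
\]
In particular, $(\rR j_*K)|_E\in\pD^{\geq0}(E)$.
\end{proposition}

\begin{proof}
The functor $\Phi(K)=i^!((\rR j_*K)|_E)$ preserves $D^{\geq0}$. It commutes with direct sums there, because $j$ is affine and $E$ is noetherian. By Lemma~\ref{lemma:devissage}, we only need to show that $\Phi(I_y)\in D^{\geq\delta(y)-e}$ for each $y\in\Spec R[1/p]$.

Let $S$ be the image of $R$ in $k(y)$. It is an admissible domain with $\dim S[1/p]=\delta(y)$. Let $\pi\colon\Spec S^+\to\Spec R$ be the natural map. By Remark~\ref{rmk:aic}, applied to $V=\Spec S$, we have $\rR j_*I_y=\pi_*\Fp$. Since $\pi$ is integral, $\pi_*$ is exact and commutes with restriction to $E$ and with $i^!$. The schemes $\Spec S^+/(u,\m)$ and $\Spec S^+/u$ have the same \'etale site. So the required bound is Proposition~\ref{prop:depth}.
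\end{proof}

\begin{thm}\label{thm:nearby}
Let $\X$ be an admissible formal $\O_C$-scheme, and let $P\in\pD^{\geq0}_{zc}(\X_\eta)$. Then $i^!\rR\lambda_*P\in D^{\geq-e}$ for every closed immersion $i\colon Z\to\X_s$ with $\dim Z\leq e$. In particular, $\rR\lambda_*P\in\pD^{\geq0}(\X_s)$.
\end{thm}

\begin{proof}
The statement is local, so let $\X=\Spf R$ and view $P$ as a complex on $\Spec R[1/p]$. Huber's comparison theorem \cite[Th.~3.5.13]{Huber} gives
\begin{equation}\label{eqn:huber}
\rR\lambda_*P\simeq(\rR j_*P)|_{\X_s}.
\end{equation}
Now apply Proposition~\ref{prop:divisor} with $u=p$.
\end{proof}

\section{Artin--Grothendieck vanishing with compact supports}

In this section we prove the first two parts of Theorem~\ref{thm:intro-main}, by computing compactly supported cohomology on the special fiber.

\subsection{Vanishing on the special fiber}

\begin{proposition}\label{prop:char-p}
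Let $Y$ be an affine scheme of finite type over $k$, and let $K\in\pD^{\geq0}(Y)$. Then $\rR\Gamma_c(Y,K)\in D^{\geq0}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:devissage}, it is enough to show that $\rH^n_c(Y,I_y)=0$ for $n<v=\delta(y)$. We may assume that $v\geq1$. By Noether normalization of $\overline{\{y\}}$, we may also assume that $y$ is the generic point of $Y=\A^v_k$.

Put $V=(\PP^v_k)^+$, and let $j$ be the inclusion of the preimage of $\A^v_k$. By Remark~\ref{rmk:aic}, the group in question is $\rH^n(V,j_!\Fp)$. The hyperplane at infinity pulls back to a divisor with ideal $\O_V(-1)$, and there is an Artin--Schreier sequence
\[
0\to j_!\Fp\to\O_V(-1)\xrightarrow{\,a\mapsto a^p-a\,}\O_V(-1)\to0.
\]
Clearly $\rH^0(V,\O_V(-1))=0$. For $0<n<v$, the group $\rH^n(V,\O_V(-1))$ vanishes by \cite[Th.~1.2]{HH}: on a projective variety in characteristic $p$, the intermediate cohomology of every twist $\O(t)$ is killed by a finite cover. The long exact sequence gives the result.
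\end{proof}

\begin{lemma}\label{lemma:compare}
Let $\X$ be an admissible formal $\O_C$-scheme that is proper over an affine admissible one. For $F\in D^+(\X_\eta)$ and an open subset $\U\subset\X$, there is an isomorphism
\[
\rR\Gamma_c(\U_\eta,F)\simeq\rR\Gamma_c(\U_s,\rR\lambda_*F),
\]
compatible with the maps induced by $\U\subset\X$.
\end{lemma}

\begin{proof}
For torsion coefficients, $\rR\lambda_*$ commutes with extension by zero from an open formal subscheme \cite[Cor.~3.5.11]{Huber}. So it is enough to construct the isomorphism for $\U=\X$, functorially in $F$. Choose a proper map $\X\to\Spf T_n$. Both sides are compatible with direct image along this map, so we may assume that $\X=\Spf T_n$. Let $j$ be its open immersion into formal projective space. Then
\[
\rR\Gamma_c(\D^n,F)=\rR\Gamma(\PP^{n,\an}_C,j_!F)=\rR\Gamma(\PP^n_k,\rR\lambda_*j_!F)\simeq\rR\Gamma(\PP^n_k,j_!\rR\lambda_*F).\qedhere
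\]
\end{proof}

\subsection{Affinoids and their Weierstrass domains}

\begin{thm}\label{thm:vanishing}
Let $X$ be an affinoid space over $C$, and let $P\in\pD^{\geq0}_{zc}(X)$. Then $\rR\Gamma_c(X,P)\in D^{\geq0}$. For every Weierstrass domain $X'\subset X$, the map $\rH^0_c(X',P)\to\rH^0_c(X,P)$ is injective.
\end{thm}

\begin{proof}
Choose an affine admissible model $\Spf R$ of $X$. The first claim follows from Lemma~\ref{lemma:compare}, Theorem~\ref{thm:nearby} and Proposition~\ref{prop:char-p}.

For the second claim, we impose the inequalities defining $X'$ one at a time. So we may assume that $X'=\{|g|\leq|p^N|\}$ with $g\in R$ and $N\geq0$. Let $\X$ be the admissible blow-up of $\Spf R$ in the ideal $(g,p^N)$. It has two affine charts. On the first chart $\U$, the ideal is generated by $p^N$, and $\U_\eta=X'$. On the second chart $\Spf R_2$, it is generated by $g$, so $p^N=gu$ for some $u\in R_2$.

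The closed complement of $\U_s$ in $\X_s$ is the affine scheme $E=\Spec R_2/(u,\m)$. By Lemma~\ref{lemma:compare}, there is an exact triangle
\[
\rR\Gamma_c(X',P)\to\rR\Gamma_c(X,P)\to\rR\Gamma_c\big(E,(\rR\lambda_*P)|_E\big).
\]
Since $u$ divides $p^N$, Proposition~\ref{prop:divisor} and \eqref{eqn:huber} show that $(\rR\lambda_*P)|_E\in\pD^{\geq0}(E)$. By Proposition~\ref{prop:char-p}, the third term of the triangle has no cohomology in degree $-1$. This proves injectivity.
\end{proof}

\section{Finiteness}

It remains to prove the finiteness statements of Theorems~\ref{thm:intro-main} and~\ref{thm:intro-nearby}. We deduce the second from the first.

\subsection{Compactly supported cohomology}

We first restate partial algebraization in the form that we use. Fix $d\geq1$, and put $A'=T_{d-1}[1/p]$ and $A=T_d[1/p]$. A \emph{Weierstrass polynomial} is a monic element of $T_{d-1}[x_d]$.

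\begin{lemma}[Gabber--Zavyalov]\label{lemma:algebraize}
Let $f$ be a Weierstrass polynomial, and let $W\to\Spec A[1/f]$ be finite \'etale. Then there is an affine \'etale $A'[x_d]$-scheme $\widetilde W$ such that $W$ is isomorphic, over $A$, to an open and closed subscheme of $\widetilde W\otimes_{A'[x_d]}A$.
\end{lemma}

\begin{proof}
Put $R=T_{d-1}[x_d]$. Choose a finite $T_d$-subalgebra $B\subset\O(W)$ with $B[1/pf]=\O(W)$. It is $\O_C$-flat, hence finitely presented over $T_d$. By \cite[Th.~2.10]{GZ}, a finite, finitely presented $T_d$-algebra that is \'etale away from $\mathrm V(pf)$ descends to such an algebra over the henselization $R^{\mathrm h}_{(p)}$. (\'Etaleness descends because $R^{\mathrm h}_{(p)}\to T_d$ is faithfully flat \cite[Lem.~2.8]{GZ}.)

Spreading out, we find an \'etale $R$-algebra $R_1$, an $R$-algebra map $R_1\to T_d$, and a finite \'etale $R_1[1/pf]$-scheme $\widetilde W$ with $\widetilde W\otimes_{R_1}T_d\simeq W$. The diagonal of $\Spec R_1\to\Spec R$ is open and closed. Therefore $W$ is open and closed in $\widetilde W\otimes_RT_d$.
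\end{proof}

\begin{thm}\label{thm:finite}
Let $X$ be an affinoid space over $C$, and let $P\in\pD^{\geq0}_{zc}(X)$. Then $\rH^0_c(X,P)$ is finite.
\end{thm}

\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being clear. By Noether normalization and Lemma~\ref{lemma:basic}(1), we may assume that $X=\D^d$. All operations on sheaves below are performed on schemes and then analytified. They preserve bounded constructible complexes \cite[Exp.~XIII]{ILO}.

\smallskip
{\it Step~$1$. We reduce to $P=\rR h_*\Fp[d]$, where $h\colon W\to\Spec A$ is as in Lemma~\ref{lemma:algebraize}.} Choose $f\neq0$ in $A$ such that $P$ has lisse cohomology sheaves on $U=\Spec A[1/f]$. After changing coordinates and multiplying by a unit, we may assume that $f$ is a Weierstrass polynomial \cite[Lem.~2.18]{GZ}. Let $j$ and $i$ be the inclusions of $U$ and of its complement. The group $\rH^0_c(X,i_*i^!P)$ is finite by Lemma~\ref{lemma:basic}(1) and the induction hypothesis. So we may replace $P$ by $\rR j_*(P|_U)$.

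The condition at the generic point shows that $P|_U\in D^{\geq-d}$. Put $L=\mathcal H^{-d}(P|_U)$. By Lemma~\ref{lemma:basic}, the complex $\rR j_*\tau^{>-d}(P|_U)$ lies in $\pD^{\geq1}$. Theorem~\ref{thm:vanishing} then allows us to replace $P$ by $\rR j_*L[d]$.

Finally, embed $L$ in $g_*\Fp$ for a finite \'etale map $g\colon W\to U$, and let $L'$ be the cokernel. By Theorem~\ref{thm:vanishing}, $\rH^{-1}_c(X,\rR j_*L'[d])=0$. Hence $\rH^0_c(X,\rR j_*L[d])$ injects into $\rH^0_c(X,\rR h_*\Fp[d])$, where $h=j\circ g$.

\smallskip
{\it Step~$2$. We pass from the disc to the affine line in the last coordinate.} Let $\widetilde h\colon\widetilde W\to\A^1_{A'}$ be given by Lemma~\ref{lemma:algebraize}, and put $Q=\rR\widetilde h_*\Fp[d]$. Then $Q\in\pD^{\geq0}(\A^1_{A'})$ by Lemma~\ref{lemma:basic}. For $n\geq0$, put $A_n=A'\langle p^nx_d\rangle$ and $X_n=\Spa(A_n,A_n^\circ)$. Thus $X_0=X$, each $X_n$ is a Weierstrass domain in $X_{n+1}$, and their union is $\D^{d-1}\times\A^{1,\an}$.

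The map $A'[x_d]\to A_n$ is ind-smooth \cite[Rmk.~B.7]{GZ}. By smooth base change, the pullback of $Q$ to $\Spec A_n$ is the derived direct image of $\Fp[d]$ from $\widetilde W\otimes_{A'[x_d]}A_n$. This has two consequences. First, $Q|_{X_n}\in\pD^{\geq0}_{zc}(X_n)$, by Lemma~\ref{lemma:basic}. Second, $P$ is a direct summand of $Q|_{X_0}$. Theorem~\ref{thm:vanishing} therefore gives injections
\[
\rH^0_c(X,P)\hookrightarrow\rH^0_c(X_0,Q)\hookrightarrow\varinjlim_n\rH^0_c(X_n,Q)=\rH^0_c(\D^{d-1}\times\A^{1,\an},Q).
\]
For the last equality, extend all sheaves by zero to $(\PP^{d-1}\times\PP^1)^{\an}$, where cohomology commutes with filtered colimits.

\smallskip
{\it Step~$3$. We integrate along the affine line.} Let $q\colon\A^1_{A'}\to\Spec A'$ be the projection. For torsion sheaves, $\rR q_!$ commutes with analytification \cite[Th.~3.7.2 and Th.~5.7.2]{Huber}. Hence
\[
\rH^0_c(\D^{d-1}\times\A^{1,\an},Q)\simeq\rH^0_c(\D^{d-1},\rR q_!Q).
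\]
Since $q$ is affine, $\rR q_*$ is perverse right $t$-exact by the affine Lefschetz theorem \cite[Exp.~XV, Th.~1.1.2]{ILO}. The prime $p$ is invertible on these schemes, so Verdier duality is available on them \cite[Exp.~XVII]{ILO}. It shows that $\rR q_!$ is left $t$-exact. Thus $\rR q_!Q\in\pD^{\geq0}_{zc}(\D^{d-1})$, and the group above is finite by the induction hypothesis.
\end{proof}

\begin{cor}\label{cor:stein}
Let $X$ be a Stein space over $C$, and let $P\in\pD^{\geq0}_{zc}(X)$. Then $\rH^i_c(X,P)=0$ for $i<0$, and $\rH^0_c(X,P)$ is a countable increasing union of finite groups.
\end{cor}

\begin{proof}
Write $X=\bigcup_nX_n$, with $X_n$ a Weierstrass domain in $X_{n+1}$. Then $\rH^i_c(X,P)=\varinjlim_n\rH^i_c(X_n,P)$ by \cite[Prop.~5.4.5]{Huber}. Now use Theorems~\ref{thm:vanishing} and~\ref{thm:finite}.
\end{proof}

\subsection{Local cohomology}

We need the following standard fact about regular schemes of characteristic $p$.

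\begin{lemma}\label{lemma:purity}
Let $B$ be a regular local $\Fp$-algebra of dimension $c\geq1$, with maximal ideal $\mathfrak n$. Then $\rH^n_{\mathfrak n}(\Spec B,\Fp)=0$ for $n\leq c$.
\end{lemma}

\begin{proof}
By the Artin--Schreier sequence, the groups vanish for $n<c$, and the group in degree $c$ consists of the Frobenius-fixed classes in $\rH^c_{\mathfrak n}(B)$. Let $J$ be the annihilator of such a class. Frobenius is flat, so $J=J^{[p]}\subset J^2$. Also $J\neq0$, since it contains a power of $\mathfrak n$. By Nakayama's lemma, $J=B$.
\end{proof}

\begin{thm}\label{thm:local-finite}
Let $\X$ be a quasi-compact admissible formal $\O_C$-scheme, let $Z\subset\X_s$ be closed of dimension at most $e$, and let $P\in\pD^{\geq0}_{zc}(\X_\eta)$. Then $\rH^n_Z(\X_s,\rR\lambda_*P)$ is zero for $n<-e$ and finite for $n=-e$.
\end{thm}

\begin{proof}
Put $K=\rR\lambda_*P$, and let $i$ be the inclusion of $Z$. Theorem~\ref{thm:nearby} gives the vanishing. It also shows that $N=\rH^{-e}_Z(\X_s,K)$ is the group of global sections of the sheaf $\mathcal H=\mathcal H^{-e}(i^!K)$.

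\smallskip
{\it Step~$1$. We reduce to $\X=\Spf T_d$ and $Z=\A^e_k\times\{0\}$.} Using a finite open cover, we may assume that $\X=\Spf R$. Let $d=\dim R[1/p]$. If $e>d$, then $N=0$, so suppose that $e\leq d$. Choose $T_d\to R$ as in Lemma~\ref{lemma:noether}, and let $Z'\supset Z$ be the preimage of $\A^e_k\times\{0\}$. Since $\dim Z'\leq e$, the group $N$ is the subgroup of $\rH^{-e}_{Z'}(\X_s,K)$ formed by the sections supported on $Z$. We may therefore replace $Z$ by $Z'$ and push $P$ forward to $\D^d$.

\smallskip
{\it Step~$2$. We embed $N$ in the compactly supported cohomology of an affinoid.} A section of $\mathcal H$ that vanishes at the generic point of $Z$ lies in $\rH^{-e}_{Z''}(\X_s,K)$ for some $Z''$ of dimension less than $e$. This group is zero. So $N$ injects into the generic stalk of $\mathcal H$.

Let $\U\subset\X$ be the affine open with special fiber $U=\Gm^e\times\A^{d-e}_k$, and put $G=Z\cap U=\Gm^e$. Write $N_G$ for the constant sheaf on $G$ with value $N$, viewed as a sheaf on $U$. The tautological map $N_G\to\mathcal H|_G$ gives a morphism
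\[
\alpha\colon N_G[e]\to K|_U.
\]
We claim that its cone lies in $\pD^{\geq0}(U)$. Since $K|_U\in\pD^{\geq0}(U)$, there is nothing to check at points outside $G$. At the generic point of $G$, the condition is the injectivity just proved. At any other point $y\in G$, Lemma~\ref{lemma:purity}, applied to the strict henselization of $\O_{G,y}$, gives $i_y^!N_G[e]\in D^{\geq1-\delta(y)}$. This proves the claim.

By Proposition~\ref{prop:char-p}, the map $\alpha$ is injective on $\rH^0_c(U,-)$. We have $\rR\Gamma_c(\Gm,\Fp)\simeq\Fp[-1]$, so $\rH^e_c(G,\Fp)\simeq\Fp$ by the K\"unneth formula. With Lemma~\ref{lemma:compare}, we obtain
\[
N\simeq\rH^0_c(U,N_G[e])\hookrightarrow\rH^0_c(U,K)\simeq\rH^0_c(\U_\eta,P).
\]
The last group is finite by Theorem~\ref{thm:finite}.
\end{proof}

\begin{cor}\label{cor:concave}
Let $\X$ be an admissible formal model of a smooth proper rigid space of pure dimension $d$. Let $\U\subset\X$ be an open subset whose complement $Z$ has dimension at most $d-c$, and let $L$ be a local system on $\X_\eta$. Then $\rH^n(\X_\eta,L)\to\rH^n(\U_\eta,L)$ is bijective for $n\leq c-2$, and $\rH^{c-1}(\U_\eta,L)$ is finite.
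\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:local-finite} with $P=L[d]$ and $e=d-c$. It shows that $\rH^n_Z(\X_s,\rR\lambda_*L)$ is zero for $n<c$ and finite for $n=c$. The groups $\rH^n(\X_\eta,L)$ are finite by \cite[Th.~1.1]{Scholze}. Both claims now follow from the long exact sequence of cohomology with supports.
\end{proof}

\subsection{Failure of finiteness in the next degree}

We end with the standard example showing that Theorem~\ref{thm:finite} is sharp. It concerns the perverse sheaf $P=\Fp[1]$ on the disc.

\begin{lemma}\label{lemma:example}
The group $\rH^2_c(\D^1,\Fp)$ is infinite.
\end{lemma}

\begin{proof}
We identify $\Fp$ with $\mu_p$. The closure $\overline{\D}{}^1$ of $\D^1$ in $\PP^{1,\an}_C$ has one additional point $\xi$, of rank $2$. There is an exact sequence
\[
\rH^1(\overline{\D}{}^1,\mu_p)\to\rH^1(\{\xi\},\mu_p)\to\rH^2_c(\D^1,\mu_p).
\]
By Kummer theory, the first group is $C\langle x\rangle^\times/p$. The second is $F^\times/p$, where $F$ is the henselization of the residue field of $\xi$ \cite[Prop.~2.3.10]{Huber}. The rank $1$ valuation of $F$ has value group $|C^\times|$, and its residue field $\kappa$ is the henselization of $k(x)$ at infinity. Since $C^\times$ is $p$-divisible, reduction defines a surjection $F^\times/p\to\kappa^\times/p$. It kills the units of $C\langle x\rangle$, because they reduce to constants after scaling. Finally, the elements $x-a$ with $a\in k$ have distinct logarithmic derivatives, so they give infinitely many classes in $\kappa^\times/p$.
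\end{proof}

\end{document}
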